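\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\wind}{\operatorname{wind}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}
\hfill Claude. Autonomous unpublished manuscript\\

\noindent
{\Large\bf Rogue waves and the phase shift for the nonlinear Schr\"odinger equation}
\vskip 7mm

\begin{abstract}
We study the smooth solutions of the focusing nonlinear Schr\"odinger equation that become locally constant, of modulus 1, at infinity in the $(x,t)$-plane. No rate of convergence, no integrability and no bound on derivatives is assumed. We prove that the shift of the phase from the distant past to the distant future is never negative, and that it vanishes only for the rational solutions of Ohta and Yang. In particular, their family contains every solution that tends to 1 at infinity. We also construct non-rational solutions with a positive phase shift. The rational solutions are identified by the method that Kac and van de Leur used for polynomial tau-functions.\\
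\ \\
{\it Keywords:} NLS equation, rogue waves, tau-functions, Schur polynomials\\
\ \\
{\it Math. Subject Classification (2020):} 35Q55, 35B53, 37K10, 37K15
\end{abstract}

\section{Introduction}

In \cite{P} D.~H.~Peregrine found the solution $1-4(1+2it)/(1+4x^2+4t^2)$ of the focusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{NLS}
i\psi_t+\tfrac12\psi_{xx}+(|\psi|^2-1)\psi=0 .
\end{equation}
It satisfies the boundary condition
\begin{equation}\label{BC}
\psi(x,t)\to1\quad\text{as}\quad x^2+t^2\to\infty ,
\end{equation}
and solutions of (\ref{NLS}), (\ref{BC}) are now called rogue waves.

Rational rogue waves of higher order were found in \cite{AAS}, \cite{DGKM} and \cite{GLL}. Ohta and Yang \cite{OY} gave, for every order $N$, a determinant formula with $N$ complex parameters, translations included; see \cite{YY} and \cite{C} for later formulas. Bilman and Miller \cite{BM} placed the rational rogue waves in an inverse scattering transform. These papers construct solutions, and leave open whether the problem (\ref{NLS}), (\ref{BC}) has others. The closest published classification known to us is that of Liu, Wei and Yang \cite{LWY}, who proved that algebraically decaying solutions of the elliptic Boussinesq equation are rational. Equation (\ref{NLS}) is not elliptic. Its linearization at $\psi=1$ has an infinite-dimensional space of dispersive wave packets that tend to 0 in all directions of the plane, so one might expect many more rogue waves.

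Kac and van de Leur \cite{KL} found all polynomial tau-functions of the reductions of the multi-component KP hierarchy from two observations. A subspace that is stable under the shift operator $\Lambda$ is spanned by chains $f,\Lambda f,\Lambda^2f,\ldots$, and the coefficients of $f$ can be absorbed into shifts of the arguments of elementary Schur polynomials. We apply these observations at a branch point of the spectral curve of the solution $\psi=1$. This gives all solutions whose resolvent is rational with poles only at the branch points (Theorem \ref{Talg}).

We then consider the \emph{localized} solutions. These become locally constant of modulus 1 at infinity, but their phase may depend on the direction. We prove that the phase shift of such a solution between $t=-\infty$ and $t=+\infty$ is non-negative, and that it is zero exactly for the rational rogue waves (Theorem \ref{Tmain}). Hence \emph{the solutions of Ohta and Yang are all the smooth solutions of (\ref{NLS}), (\ref{BC})} (Corollary \ref{Cmain}). Since there is no rate of decay, scattering theory is not available. We use a winding number argument at the branch points, and a sum rule along the time axis on the continuous spectrum. The sum rule is related to the ``theta condition'' of scattering theory in the variable $x$, see \cite{FT}, \cite{BK}.

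In the last section we show that dispersive waves do give non-rational localized solutions (Theorem \ref{Tex}). Thus it is only through their phase that (\ref{BC}) excludes them. We do not classify the solutions with positive phase shift.

Throughout, a solution is a $C^\infty$ function on $\mathbb R^2$.

\section{The Lax formulation of NLS}

Write $X=(x,t)$ and $\sigma_3=\operatorname{diag}(1,-1)$. Equation (\ref{NLS}) is the compatibility condition (see e.g.\ \cite{BM}) of the system
\begin{equation}\label{Lax}
\Psi_x=U\Psi,\qquad \Psi_t=V\Psi,\qquad V=\lambda U+W,
\end{equation}
where
\[
U=\begin{pmatrix}-i\lambda&\psi\\-\bar\psi&i\lambda\end{pmatrix},\qquad
W=\frac i2\begin{pmatrix}|\psi|^2-1&\psi_x\\ \bar\psi_x&1-|\psi|^2\end{pmatrix}.
\]
Let $\Phi(X,\lambda)$ be the matrix solution with $\Phi(0,\lambda)=I$. It is entire in $\lambda$, of order at most 2, it has determinant 1, and $\Phi(X,\bar\lambda)^*\Phi(X,\lambda)=I$. If $\Psi$ solves (\ref{Lax}) at $\lambda$, then $(-\bar\Psi_2,\bar\Psi_1)^T$ solves it at $\bar\lambda$.

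For $|\omega|=1$ let $U_\omega$ be the matrix $U$ with $\psi$ replaced by $\omega$. Put
\begin{equation}\label{z}
\lambda=\tfrac i2(z^{-1}+z),\qquad k=\tfrac12(z^{-1}-z),\qquad \beta(X,z)=k(x+\lambda t).
\end{equation}
Then $k^2=-\lambda^2-1$, and $(1,-z\bar\omega)^T$ is an eigenvector of $U_\omega$ with eigenvalue $k$. Real $\lambda$ correspond to imaginary $z$, and the branch points $\lambda=\pm i$ to $z=\pm1$.

A \emph{resolvent} of a smooth function $\psi$ is a traceless series
\[
R=-i\lambda\sigma_3+R_0+R_1\lambda^{-1}+\cdots,\qquad R_x=[U,R],\qquad R^2=-(\lambda^2+1)I .
\]
The two equations determine recursively the off-diagonal and the diagonal parts of the $R_j$. So the resolvent is unique, and the first two steps give
\begin{equation}\label{Rexp}
R=U+\lambda^{-1}W+O(\lambda^{-2}).
\end{equation}
We need the following form of the Zakharov--Shabat dressing argument.

\begin{lemma}\label{Ldress}
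Let $G(X,\lambda)=I+G_1\lambda^{-1}+\cdots$ be smooth in $X$ and holomorphic for large $\lambda$, with $G(X,\bar\lambda)^*G(X,\lambda)=I$. Put $F=Ge^{(x+\lambda t)U_1}$. If $dF\,F^{-1}$ extends to an entire function of $\lambda$, then $\psi=1+2i(G_1)_{12}$ solves (\ref{NLS}), $F$ solves (\ref{Lax}), and the resolvent of $\psi$ is $R=GU_1G^{-1}$.
\end{lemma}

\pf We have $dF\,F^{-1}=R\,(dx+\lambda\,dt)+O(\lambda^{-1})$. So $F_xF^{-1}$ and $F_tF^{-1}$ are the polynomial parts of $R$ and $\lambda R$. The first is $U_1+i[\sigma_3,G_1]$, which equals $U$ because $G_1^*=-G_1$. Hence $R=FU_1F^{-1}$ is the resolvent, and the second is $V$ by (\ref{Rexp}).\epf

\section{Rational solutions of NLS}

The elementary Schur polynomials are defined by $\exp\sum_{j\ge1}t_j\zeta^j=\sum_{j\ge0}s_j(t_1,t_2,\ldots)\zeta^j$. Let $N\ge0$ and $a\in\mathbb C^N$, and put $a(\zeta)=\sum_{j=1}^Na_j\zeta^{2j-1}$. Define the shifted times $t_{2j-1}$ by
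\[
\xi(\zeta)=x\sinh\zeta+\tfrac{it}2\sinh2\zeta+a(\zeta)=\sum_{j\ge1}t_{2j-1}\zeta^{2j-1},
\]
and let $p_j(c)=s_{2j-1}(t_1+c,0,t_3,0,\ldots)$. For $n=0,1$ and $1\le j,l\le N$ put
\begin{equation}\label{M}
M^{(n)}_{jl}=\int_{\mathbb R}\frac{p_j(n+iy)\,\overline{p_l(-n+iy)}}{\cosh\pi y}\,dy
=[\zeta^{2j-1}\kappa^{2l-1}]\,\frac{e^{\xi(\zeta)+\bar\xi(\kappa)+n(\zeta-\kappa)}}{\cosh\frac{\zeta-\kappa}2}.
\end{equation}
Here the brackets denote a Taylor coefficient, and $\bar\xi$ is the series with conjugate coefficients. The two expressions agree because $\int e^{iys}(\cosh\pi y)^{-1}dy=(\cosh\frac s2)^{-1}$. The matrix $M^{(0)}$ is the Gram matrix of polynomials of distinct degrees, so it is positive definite. We set
\begin{equation}\label{psiN}
\tau_n=\det M^{(n)},\qquad \psi_{N,a}=\tau_1/\tau_0 .
\end{equation}
For $N=0$ this is the constant 1, and for $N=1$ it is a translate of Peregrine's solution.

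Up to the sign $(-1)^N$, these are the solutions of \cite{OY}, Theorem 2. Indeed, replace their $t$ by $-t/2$, put $p=e^\zeta$, $q=e^\kappa$, and take $e^{\zeta/2+a(\zeta)}$ as the generating series of their constants. Their kernel then differs from that in (\ref{M}) by $(-1)^n$ and by even functions of $\zeta$ and of $\kappa$. The even functions act triangularly on rows and columns, and cancel in the quotient. By \cite{OY}, Section 3.5, $\tau_0$ and $\tau_1$ have the same part of top degree, a positive multiple of $(x^2+t^2)^{N(N+1)/2}$. Hence $\psi_{N,a}$ satisfies (\ref{BC}).

\begin{theorem}\label{Talg}
The following conditions on a function $\psi$ are equivalent.

(a) $\psi$ solves (\ref{NLS}), and its resolvent is the expansion of a matrix $R(X,\lambda)=\Phi R(0,\lambda)\Phi^{-1}$ which is rational in $\lambda$, has no finite poles other than $\pm i$, and satisfies $R(X,\bar\lambda)^*=-R(X,\lambda)$.

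(b) $\psi=c\,\psi_{N,a}$ with $|c|=1$, $N\ge0$ and $a\in\mathbb C^N$.

\noindent The data $c,N,a$ are determined by $\psi$.
\end{theorem}

\pf Let $\mathcal O$ be the ring of holomorphic germs at $\lambda=i$, let $H=\mathcal O^2$, and let $\Lambda=\lambda-i$. By a \emph{dressing matrix} we mean a product of simple factors $I-\frac{2i}{\lambda+i}\Pi$, where $\Pi$ is an orthogonal projection of rank one (cf.\ \cite{TU}). It satisfies
\begin{equation}\label{unit}
G(\infty)=I,\qquad G(\bar\lambda)^*G(\lambda)=I,\qquad G\text{ has no pole other than }-i .
\end{equation}
A simple factor maps $H$ onto $\{h\in H\,|\,\Pi h(i)=0\}$, and its inverse maps $H$ onto $H+\Lambda^{-1}\Pi\,\mathbb C^2$. By induction, every submodule of finite codimension in $H$ has the form $GH$, for a dressing matrix $G$. Likewise every module of meromorphic germs that contains $H$ with finite codimension has the form $G^{-1}H$. By Liouville's theorem $GH$ determines $G$.

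Assume (a), and let $N$ be the order of the pole of $R=R(0,\cdot)$ at $i$. We first find a chain. If $N\ge1$, then $\Lambda^NR|_{\lambda=i}$ is a non-zero nilpotent matrix. Choose $e\in\mathbb C^2$ outside its kernel. Then $e$ and $e'=\Lambda^NRe$ form a basis of $H$, and the module $\mathcal O\Lambda^Ne+\mathcal Oe'$ is $R$-invariant, since $R^2$ is a scalar. Write this module as $G_0H$. If $N=0$, take $G_0=I$.

The matrix $G_0^{-1}RG_0$ is regular at $i$, and by symmetry at $-i$. So it equals $-i\lambda\sigma_3$ plus a constant skew-Hermitian matrix. Its square is $-\lambda^2-1$, hence it is some $U_\omega$. After multiplying $\psi$ by a constant of modulus 1 we may assume that
\[
R=G_0U_1G_0^{-1}.
\]
For $N\ge1$ put $\eta=G_0^{-1}\Lambda^Ne$. Then $\eta,U_1\eta$ is a basis of $H$, and $G_0^{-1}H$ is spanned by $H$ and the single chain
\begin{equation}\label{chain}
f,\ \Lambda f,\ \ldots,\ \Lambda^{N-1}f,\qquad f=\Lambda^{-N}\eta .
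\end{equation}
For $N=0$ the chain is empty.

Next we absorb the coefficients of $f$ into shifts, as in \cite{KL}. Put $z=e^{-\zeta}$, so that $\lambda=i\cosh\zeta$, $k=\sinh\zeta$, and $\mathcal O$ consists of the even germs in $\zeta$. Let $v(\zeta)=(e^{\zeta/2},-e^{-\zeta/2})^T$. The map
\[
h(\zeta)\mapsto\{h\}=\frac{h(\zeta)v(\zeta)-h(-\zeta)v(-\zeta)}{2\zeta}
\]
is an isomorphism of $\mathcal O$-modules from the holomorphic germs in $\zeta$ onto $H$. It turns multiplication by $\sinh\zeta$ into $U_1$. So $\eta=\{h\}$ with $h(0)\ne0$. Write $h$ as an even unit times the exponential of an odd germ. The even unit and the terms of order $>2N$ do not affect the span of $H$ and (\ref{chain}). Hence, for a unique $a\in\mathbb C^N$,
\[
G_0^{-1}H=H_a,\qquad\text{where}\quad H_a=H+\mathcal O\,\Lambda^{-N}\{e^{a(\zeta)}\}.
\]

Now let $G(X)=\Phi(X)G_0e^{-(x+\lambda t)U_1}$. Then $R(X)=GU_1G^{-1}$ and
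\[
G_x=(U-R)G,\qquad G_t=(V-\lambda R)G .
\]
By (\ref{Rexp}) both coefficients are $O(\lambda^{-1})$, so $G$ is holomorphic at infinity and satisfies (\ref{unit}). Moreover
\begin{equation}\label{Hxi}
G(X)^{-1}H=e^{(x+\lambda t)U_1}H_a=H+\mathcal O\,\Lambda^{-N}\{e^\xi\}.
\end{equation}

Conditions (\ref{unit}) and (\ref{Hxi}) determine $G$ explicitly. The coefficient of $(\lambda'-i)^{j-1}$ in $\{e^\xi\}(\lambda')/(\lambda-\lambda')$ is the principal part of $\Lambda^{-j}\{e^\xi\}$. So these principal parts, for $1\le j\le N$, span the same space as the vectors
\[
f_j(\lambda)=[\zeta^{2j-1}]\,\frac{e^{\xi(\zeta)}v(\zeta)}{\lambda-i\cosh\zeta},\qquad 1\le j\le N .
\]
The columns of $G^{-1}-I$ lie in this space. Hence $G(\lambda)=I+\sum_lC_lf_l(\bar\lambda)^*$ for some vectors $C_l\in\mathbb C^2$. Since $G\Lambda^{-N}\{e^\xi\}\in H$, the coefficients of $\zeta,\zeta^3,\ldots,\zeta^{2N-1}$ in $Ge^\xi v$ vanish. Put $b^\pm_j=p_j(\pm\frac12)$ and $B_j=[\zeta^{2j-1}]e^\xi v=(b_j^+,-b_j^-)^T$. Using
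\[
\frac{v(\kappa)^Tv(\zeta)}{\cosh\zeta+\cosh\kappa}=\frac1{\cosh\frac{\zeta-\kappa}2},
\]
we obtain $B_j=i\sum_lM^{(0)}_{jl}C_l$, which determines the $C_l$. The coefficient of $\lambda^{-1}$ in $G$ is $G_1=\sum_lC_lB_l^*$, and (\ref{Rexp}) gives
\[
\psi=1+2i(G_1)_{12}=1-2(b^-)^*\bigl(M^{(0)}\bigr)^{-1}b^+ .
\]
By (\ref{M}), $M^{(1)}=-M^{(0)}+2b^+(b^-)^*$. Taking determinants gives $\psi=(-1)^N\psi_{N,a}$, which proves (b).

Conversely, given $N$ and $a$, let $G(X)$ be the dressing matrix satisfying (\ref{Hxi}). It is smooth in $X$ by the formula just found. For $F=Ge^{(x+\lambda t)U_1}$ the module $F^{-1}H=H_a$ does not depend on $X$. So $F(X)F(0)^{-1}$ and its inverse are regular at $i$, and by symmetry at $-i$. Lemma \ref{Ldress} now gives (a).

Finally, $c$ is the limit of $\psi$ at infinity. In the basis $\Lambda^{-N}\eta,\,U_1\eta$ of $H_a$, where $\eta=\{e^{a(\zeta)}\}$, one sees that $N$ is the order of the pole of $R(0,\cdot)$, and that $G(0)H=\{h\in H\,|\,R(0,\cdot)h\in H\}$. So the resolvent determines $N$, $G(0)$, $H_a$ and $a$.\epf

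\section{The Weyl lines}

\begin{definition}
A solution $\psi$ of (\ref{NLS}) is called localized if
\[
|\psi(X)|\to1\quad\text{and}\quad\sup_{|Y|\le1}|\psi(X+Y)-\psi(X)|\to0\quad\text{as }X\to\infty .
\]
\end{definition}

Condition (\ref{BC}) implies that $\psi$ is localized. In this section and the next two, $\psi$ is a localized solution. It is bounded, and for large $X$ we put $\omega(X)=\psi(X)/|\psi(X)|$.

The matrix $V$ contains $\psi_x$, on which we have no bound. We remove it by averaging in $x$.

\begin{lemma}\label{Lgauge}
Let $\lambda$ range over a compact set. There is a matrix $g(X,\lambda)$, smooth in $X$ and continuous in $\lambda$, with $\|g-I\|\le\frac1{10}$, such that for every solution $\Psi$ of (\ref{Lax}) the vector $\hat\Psi=g\Psi$ satisfies
\begin{equation}\label{hat}
d\hat\Psi=A\hat\Psi,\qquad A=U_{\omega(X)}(dx+\lambda\,dt)+o(1)\quad\text{as }X\to\infty .
\end{equation}
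Moreover, uniformly for bounded $Y=(Y_1,Y_2)$,
\begin{equation}\label{step}
\Phi(X+Y)\Phi(X)^{-1}=e^{(Y_1+\lambda Y_2)U_{\omega(X)}}+o(1).
\end{equation}
All errors are uniform in $\lambda$.
\end{lemma}

\pf Take a smooth $\chi\ge0$ with integral 1 and with support close to 0, and put
\[
g=\int\chi(s)\,\Phi(x+s,t)\Phi(x,t)^{-1}ds,\qquad \hat\Psi(x,t)=\int\chi(s)\Psi(x+s,t)\,ds .
\]
By the first equation in (\ref{Lax}), $g$ is close to $I$, and $g=\int\chi(s)e^{sU_\omega}ds+o(1)$. Differentiate $\hat\Psi$ under the integral. The only terms that are not evidently of the form (\ref{hat}) contain $\psi_x$ or its conjugate. For these we integrate by parts:
\[
\int\chi(s)(\psi_x\Psi_j)(x+s)\,ds=-\int\bigl(\psi(x+s)-\psi(x)\bigr)\,\partial_s\bigl(\chi(s)\Psi_j(x+s)\bigr)\,ds=o(1)|\Psi(X)| .
\]
This proves (\ref{hat}). Integrating (\ref{hat}) from $X$ to $X+Y$ gives (\ref{step}), because $\int\chi(s)e^{sU_\omega}ds$ commutes with $U_\omega$.\epf

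Let $\Omega=\{z\,|\,\re z\ne0,\ z\ne\pm1\}$.

\begin{proposition}\label{PWeyl}
For $z\in\Omega$ there is a unique line $\ell(z)$ of solutions of (\ref{Lax}) such that, for $0\ne\Psi\in\ell(z)$,
\[
m(X,z):=-\omega(X)\frac{\Psi_2(X)}{\Psi_1(X)}\to z\quad\text{as }X\to\infty .
\]
The line depends holomorphically on $z$. This limit, and the estimate
\begin{equation}\label{growth}
\log\frac{|\Psi(X)|}{|\Psi(0)|}=\re\beta(X,z)+o(|X|),
\end{equation}
are locally uniform in $z$.
\end{proposition}

\pf This is the usual contraction argument for an exponential dichotomy. Since $k\ne0$ and $\lambda\notin\mathbb R$, there is a unit vector $Y$ with $\re\beta(Y,z)>0$. At a point $X$, use the coordinate $w=(m-z)/(m-z^{-1})$ on the lines in $\mathbb C^2$. By (\ref{step}), the passage from $X$ to $X+Y$ acts on $w$ by a M\"obius map which tends to multiplication by $e^{-2\beta(Y,z)}$ as $X\to\infty$. So for $X$ outside some disc $B$ it maps $\{|w|\le1\}$ into a fixed smaller disc, and it is a uniform contraction for the hyperbolic metric.

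Hence, for given $X$, exactly one line of solutions has $|w(X-nY)|\le1$ for all large $n$. It is holomorphic in $z$, as a uniform limit, and it has $w(X-nY)\to0$. By (\ref{step}), the property $w\to0$ is preserved by bounded displacements. So the line does not depend on $X$.

At a point $X$ such that $X+\mathbb RY$ misses $B$ we have $|w(X+nY)|\le1$ for all $n\in\mathbb Z$. Applying many steps shows that $w\to0$ when such points tend to infinity. Every point of the plane lies within bounded distance of such a point, so $w\to0$ at infinity. The argument is locally uniform in $z$. Finally, (\ref{growth}) follows from (\ref{step}).\epf

The lines $\ell(z)$ and $\ell(1/z)$ belong to the same $\lambda$ and are distinct. Let $P(X,z)$ be the projection of $\mathbb C^2$ onto the value of $\ell(z)$ at $X$, along the value of $\ell(1/z)$. By uniqueness, $\Psi\mapsto(-\bar\Psi_2,\bar\Psi_1)^T$ maps $\ell(z)$ to $\ell(-1/\bar z)$. Hence
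\begin{equation}\label{sym}
P(X,z)=\Phi P(0,z)\Phi^{-1},\quad P(X,1/z)=I-P(X,z),\quad P(X,-\bar z)=P(X,z)^* .
\end{equation}

For $\phi<\pi/2$ let $\Sigma_\phi$ be the sector $|\arg z|\le\phi$.

\begin{lemma}\label{Lsmall}
Let $z\in\pm\Sigma_\phi$ and $0\ne\Psi\in\ell(z)$.

(a) For small $z$ we have $|\Psi_2|\le C|z||\Psi_1|$ on all of $\mathbb R^2$, and $d\log\Psi_1=d\beta+O(z)$ locally uniformly in $X$.

(b) For large $z$ we have $|\Psi_1|\le C|z|^{-1}|\Psi_2|$ on all of $\mathbb R^2$, and $d\log\Psi_2=d\beta+O(z^{-1})$ locally uniformly in $X$.

(c) As $X\to\infty$, $m(X,z)/z\to1$ uniformly for $z\in\pm\Sigma_\phi$ outside any neighbourhood of $\pm1$.
\end{lemma}

\pf Let $z\in\Sigma_\phi$ be small. For $-\Sigma_\phi$ one reverses the direction of $x$. The quotient $\mu=\Psi_2/\Psi_1$ satisfies
\[
\mu_x=-\mu/z-(\bar\psi+z\mu+\psi\mu^2).
\]
For $C=(1+\sup|\psi|)/\cos\phi$, the disc $|\mu|\le C|z|$ is invariant as $x$ increases. It contains $\mu$ for $x\ll0$, hence for all $x$. Therefore, uniformly in $X$,
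\begin{equation}\label{mu}
\mu(x,t)=-\int_0^\infty e^{-s/z}\,\bar\psi(x-s,t)\,ds+O(z^3).
\end{equation}
In particular $\mu=-z\bar\psi+O(z^2)$, locally uniformly in $X$. Substituting this in
\[
\partial_x\log\Psi_1=-i\lambda+\psi\mu,\qquad
\partial_t\log\Psi_1=\lambda(-i\lambda+\psi\mu)+\tfrac i2(|\psi|^2-1+\psi_x\mu)
\]
gives (a). The symmetry $z\mapsto-1/\bar z$ gives (b). By (\ref{mu}), $m/z=1+O(z^2)+o(1)$ as $X\to\infty$, uniformly for small $z$. Together with the symmetry and Proposition \ref{PWeyl} this gives (c).\epf

Write $\wind_r$ for the winding number along the circle $|X|=r$. For $0\ne\Psi\in\ell(z)$ and large $r$, the number $\wind_r\Psi_1$ is defined and is locally constant in $z$. For small $z>0$ the function $\Psi_1$ has no zeros in the plane. Hence
\begin{equation}\label{w0}
\wind_r\Psi_1=0\quad\text{for }\re z>0,\ z\ne1,\text{ and all large }r .
\end{equation}
If $0\ne\Psi'\in\ell(1/z)$, the constant $\det(\Psi,\Psi')$ equals $\Psi_1\Psi_1'\,\bar\omega\,(z-z^{-1}+o(1))$. So $\wind_r\omega=0$ for large $r$. Thus $\omega=e^{i\theta}$, with a continuous real function $\theta$, outside a disc.

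\section{The branch points}

\begin{proposition}\label{Pbranch}
The map $z\mapsto\ell(z)$ extends holomorphically to $z=\pm1$. Hence $P(X,z)$ is meromorphic at these points.
\end{proposition}

\pf We identify a line of solutions with its value at $X=0$, a point of $\mathbb P^1$. By symmetry it suffices to treat $z=1$. Apply Lemma \ref{Lgauge} on the disc $|\lambda-i|\le\frac12$, and for a non-zero solution $\Psi$ put $y=\hat\Psi_1$. There is an $r_1$ such that, for $|X|\ge r_1$,
\begin{equation}\label{A12}
A_{12}=\alpha\,(dx+\alpha'dt),\qquad |\alpha-\omega|\le\tfrac12,\qquad |\alpha'-i|\le\tfrac34 .
\end{equation}
At a zero of $y$ we have $dy=\hat\Psi_2A_{12}$. So all zeros of $y$ in $|X|\ge r_1$ are non-degenerate and have index $+1$, and $\wind_ry$ is non-decreasing in $r$. If $\Psi\in\ell(z)$ with $z\ne1$ close to 1, then $|y/\Psi_1-1|<1$ for large $X$. By (\ref{w0}) we conclude that
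\begin{equation}\label{neg}
\wind_ry\le0\quad\text{for all }r\ge r_1\text{ for which it is defined.}
\end{equation}

Suppose that $\ell$ has an essential singularity at $z=1$. By the Casorati--Weierstrass theorem, every non-zero solution at $\lambda=i$ is a locally uniform limit of solutions in lines $\ell(z_n)$ with $z_n\to1$. So (\ref{neg}) holds for \emph{every} non-zero solution at $\lambda=i$. In particular each $y$ has finitely many zeros in $|X|\ge r_1$.

Take a basis $\Psi,\Psi'$ of solutions at $\lambda=i$, with corresponding functions $y,y'$, and put $f=y'/y$. Then
\begin{equation}\label{df}
df=\frac{\det(\hat\Psi,\hat\Psi')}{y^2}\,A_{12}.
\end{equation}
By (\ref{A12}), $f$ is an orientation preserving local diffeomorphism from $|X|>r_1$ to $\mathbb P^1$, of bounded distortion. It takes every value finitely often. By the measurable Riemann mapping theorem and Stoilow factorization (\cite{AIM}, Chapter 5), $f=h\circ\chi$, where $\chi$ is a quasiconformal homeomorphism of the plane and $h$ is meromorphic on the image of $|X|>r_1$. By Picard's theorem $h$ is meromorphic at infinity. After a change of basis we may assume that $h$ has a pole there, of order $n\ge1$.

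Near infinity $f^{1/n}$ is then single-valued and injective. It maps a large circle to a smooth, positively oriented Jordan curve around 0, whose tangent turns once. So both $f$ and its angular derivative have winding number $n$ along this circle. The functions $\alpha$ and $\det(\hat\Psi,\hat\Psi')$ have winding number 0, and the value of $dx+\alpha'dt$ on the tangent vector of the circle has winding number 1. Thus (\ref{df}) gives $n=1-2\wind_ry$, and
\[
\wind_ry'=n+\wind_ry=\frac{n+1}2>0 .
\]
This contradicts (\ref{neg}).\epf

\section{The phase shift}

Put $X_\pm=(0,\pm T)$ and $\Delta_T=\theta(X_+)-\theta(X_-)$. The \emph{phase shift} of the localized solution $\psi$ is
\[
\Theta=\liminf_{T\to+\infty}\Delta_T .
\]
It does not depend on the branch $\theta$, and it does not change when $\psi$ is translated.

\begin{theorem}\label{Tmain}
Every localized solution of (\ref{NLS}) has $\Theta\ge0$. Equality holds if and only if $\psi=c\,\psi_{N,a}$ with $|c|=1$, $N\ge0$ and $a\in\mathbb C^N$.
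\end{theorem}

For the proof write $z=re^{i\phi}$ and
\[
\langle f\rangle_\phi=\int_0^\infty f(re^{i\phi})\,\frac{dr}r .
\]
Call a function of $T$ and $z$ \emph{negligible} on a ray if it is $o(1)\min(r,r^{-1})$ as $T\to\infty$, uniformly in $r$. For non-zero $\Psi\in\ell(z)$ and $\Psi'\in\ell(1/z)$ put
\begin{align}
\nu(X,z)&=\log\|P(X,z)\|=\log\frac{|\Psi(X)||\Psi'(X)|}{|\det(\Psi,\Psi')|}\ \ge0,\label{nu}\\
\gamma_T(z)&=\log\frac{|\Psi(X_+)|}{|\Psi(X_-)|}-2T\re(k\lambda).\notag
\end{align}
Let $0<|\phi|<\pi/2$. By Lemma \ref{Lsmall}, $\langle\nu(0,\cdot)\rangle_\phi$ is finite, and $\nu(X_\pm,z)-\nu_\infty(z)$ is negligible on the ray, where
\[
\nu_\infty(z)=\log\frac{1+|z|^2}{|1-z^2|}.
\]
This function vanishes on the imaginary axis, and $\langle\nu_\infty\rangle_\phi\le C(\pi/2-\phi)$ for $\pi/4\le\phi<\pi/2$.

\begin{lemma}\label{Lsum}
For fixed $\phi\in[\pi/4,\pi/2)$ we have $\langle\gamma_T\rangle_\phi=-\phi\,\Delta_T+o(1)$ as $T\to\infty$.
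\end{lemma}

\pf Let $D$ be the disc $|z-1|<\frac12$. For $0\ne\Psi\in\ell(z)$ put
\[
u(X,z)=\Psi_1-\omega\Psi_2=\Psi_1(1+m)=-\omega\Psi_2(1+m^{-1}).
\]
By Lemma \ref{Lsmall}(c), $u\ne0$ for large $X$ and all $z\in\Sigma_\phi\setminus D$. Let $\Gamma$ be a half circle of radius $T$ from $X_-$ to $X_+$. For large $T$ the function
\[
L(z)=\int_\Gamma d\log u-2Tk\lambda
\]
is holomorphic on $\Sigma_\phi\setminus D$. By Lemma \ref{Lsmall}(a) and (b), for fixed $T$,
\[
L=O(z)\ \text{ as }z\to0,\qquad L=i\Delta_T+O(z^{-1})\ \text{ as }z\to\infty .
\]
Cauchy's theorem for $L\,dz/z$ gives
\begin{equation}\label{cauchy}
\langle\re L\rangle_{-\phi}-\langle\re L\rangle_\phi-2\phi\,\Delta_T=\re\oint_{\partial D}L\,\frac{dz}z .
\end{equation}

By Proposition \ref{Pbranch} we can choose $\Psi$ non-zero and holomorphic in $z$ on the closure of $D$. For large $X$ the number of zeros $z_j(X)$ of $u(X,\cdot)$ in $D$ is constant, since no zero crosses $\partial D$. By Proposition \ref{PWeyl} these zeros tend to 1 as $X\to\infty$. Integration by parts gives
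\[
\oint_{\partial D}L\,\frac{dz}z=-2\pi i\sum_j\bigl(\log z_j(X_+)-\log z_j(X_-)\bigr)=o(1).
\]
Since $|u|/|\Psi|=|1+m|(1+|m|^2)^{-1/2}$, Lemma \ref{Lsmall}(c) shows that $\re L-\gamma_T$ is negligible on the rays $\arg z=\pm\phi$. So (\ref{cauchy}) becomes
\[
\langle\gamma_T\rangle_{-\phi}-\langle\gamma_T\rangle_\phi=2\phi\,\Delta_T+o(1).
\]
On the other hand $\gamma_T(z)+\gamma_T(1/z)=\nu(X_+,z)-\nu(X_-,z)$ by (\ref{nu}), and this is negligible. Hence $\langle\gamma_T\rangle_{-\phi}+\langle\gamma_T\rangle_\phi=o(1)$.\epf

\begin{lemma}\label{Lineq}
There is a constant $C$ such that, for every fixed $\phi\in(\pi/4,\pi/2)$, as $T\to\infty$,
\[
\langle\nu(0,\cdot)\rangle_\phi\le(2\phi-\pi/2)\,\Delta_T+C(\pi/2-\phi)+o(1).
\]
\end{lemma}

\pf Consider the subharmonic function
\[
S_T(z)=\log\|\Phi(X_+)\|+\log\|\Phi(X_-)\|-2T\re(k\lambda),\qquad \pi/4\le\arg z\le\pi/2 .
\]
It vanishes on the imaginary axis, where $\Phi$ is unitary. Normalize $|\Psi(0)|=|\Psi'(0)|=1$, and omit $z$ from the notation. Then
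\[
\|\Phi(X)P(0)\|=e^{\nu(0)}|\Psi(X)|,\qquad\|\Phi(X)(I-P(0))\|=e^{\nu(0)}|\Psi'(X)|=\frac{e^{\nu(X)}}{|\Psi(X)|}.
\]
We have $\Phi(X_+)P(0)=P(X_+)\Phi(X_+)$ and $\|\Phi(X_-)\|=\|\Phi(X_-)^{-1}\|\ge|\Psi(X_-)|^{-1}$. This gives the lower bound
\begin{equation}\label{low}
S_T\ge\gamma_T+\nu(0)-\nu(X_+).
\end{equation}
The triangle inequality gives the upper bound
\begin{equation}\label{up}
S_T\le b_T:=\gamma_T+\nu(0)+\nu(X_-)+\frac{|\Psi'(X_+)|}{|\Psi(X_+)|}+\frac{|\Psi(X_-)|}{|\Psi'(X_-)|}.
\end{equation}

On the ray $\arg z=\pi/4$ the two quotients in (\ref{up}) are at most $e^{-cT(r^2+r^{-2})}$ for large $T$, with some $c>0$. For $r$ in a compact interval this follows from (\ref{growth}), since $\re(k\lambda)=\frac14(r^2+r^{-2})$. For the remaining $r$, note that $W$ is skew-Hermitian. So every non-zero solution of (\ref{Lax}) satisfies, uniformly in $X$,
\[
\partial_t\log|\Psi|=\im(\lambda^2)\,\frac{|\Psi_1|^2-|\Psi_2|^2}{|\Psi|^2}+O(|\lambda|),\qquad\im(\lambda^2)=\tfrac14(r^{-2}-r^2).
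\]
The claim for small and for large $r$ now follows from Lemma \ref{Lsmall}(a) and (b). With Lemma \ref{Lsum} we obtain $\langle b_T\rangle_{\pi/4}=-\frac\pi4\Delta_T+C_1+o(1)$, for a constant $C_1$.

For fixed $T$, the function $b_T$ is bounded and integrable on this ray, and $S_T\le C_T(r^2+r^{-2})$ in the sector. The sector has opening $\pi/4$, so the Phragm\'en--Lindel\"of principle applies. Thus $S_T$ is at most the Poisson integral of the boundary values $b_T$ and 0. In the variable $\log z$ the sector is a strip, and Fubini's theorem gives
\[
\langle S_T\rangle_\phi\le\frac{\pi/2-\phi}{\pi/4}\,\langle b_T\rangle_{\pi/4}.
\]
By (\ref{low}) and Lemma \ref{Lsum}, the left-hand side is at least
$\langle\nu(0,\cdot)\rangle_\phi-\langle\nu_\infty\rangle_\phi-\phi\,\Delta_T+o(1)$. The lemma follows.\epf

\noindent{\bf Proof of Theorem \ref{Tmain}.} In Lemma \ref{Lineq} take the lower limit in $T$, and then let $\phi\to\pi/2$. Since $\nu\ge0$, we get $\Theta\ge0$. The solutions $c\,\psi_{N,a}$ have a limit at infinity, so they have $\Theta=0$.

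Assume now that $\Theta=0$. Then
\begin{equation}\label{lin}
\langle\nu(0,\cdot)\rangle_\phi\le C(\pi/2-\phi),\qquad\pi/4<\phi<\pi/2 .
\end{equation}
The function $\nu(0,\cdot)$ is subharmonic and non-negative. In the variable $\log z$, apply the mean value inequality on the disc of radius $\frac12(\pi/2-\arg z)$. By (\ref{lin}) it shows that $P(0,z)$ is bounded in the whole sector $\pi/3\le\arg z<\pi/2$. So $P(0,z)$ has boundary values almost everywhere on the positive imaginary axis. By (\ref{lin}) and Fatou's lemma these projections have norm 1, hence they are Hermitian.

By (\ref{sym}), the boundary values from the two sides of the axis then agree. Thus $P(0,z)$ is holomorphic across the positive imaginary axis, and by (\ref{sym}) also across the negative one. It is bounded near $z=0$ and $z=\infty$, by the bound just obtained, (\ref{sym}) and Lemma \ref{Lsmall}. By Proposition \ref{Pbranch} it is therefore rational, with poles only at $\pm1$. Since $\Theta$ is invariant under translations, the same holds for $P(X,z)$ at every $X$. Lemma \ref{Lsmall} gives $P(X,0)=\operatorname{diag}(1,0)$.

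The matrix $R=k(2P-I)$ is invariant under $z\mapsto1/z$, so it is a rational function of $\lambda$. It is traceless, its square is $-\lambda^2-1$, and it equals $-i\lambda\sigma_3+O(1)$ at infinity. By (\ref{sym}) it satisfies condition (a) of Theorem \ref{Talg}. That theorem completes the proof.\epf

If (\ref{BC}) holds, then $\theta$ has a limit at infinity, and $\Theta=0$. This answers the question raised in the introduction.

\begin{corollary}\label{Cmain}
The smooth solutions of (\ref{NLS}), (\ref{BC}) are exactly the rational functions $\psi_{N,a}$ given by (\ref{psiN}), where $N\ge0$ and $a\in\mathbb C^N$. Distinct pairs $(N,a)$ give distinct solutions.
\end{corollary}

\section{Non-rational localized solutions}

We finish with examples for which $\Theta>0$. They come from an oscillatory Riemann--Hilbert problem of the kind studied in \cite{DZ}.

\begin{theorem}\label{Tex}
For every $\delta>0$ there is a localized solution of (\ref{NLS}) with $|\psi-1|<\delta$ on $\mathbb R^2$ which is not of the form $c\,\psi_{N,a}$. It has a positive phase shift, and so it has no limit at infinity.
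\end{theorem}

\pf For real $\lambda$ the matrix $U_1$ is skew-Hermitian, with eigenvalues $\pm i\rho$, where $\rho=\sqrt{1+\lambda^2}$. Choose a smooth matrix function $n(\lambda)\not\equiv0$ with compact support in $\mathbb R$ such that $[U_1,n]=2i\rho\,n$. Then $n^2=0$. Put $\varphi_X=2\rho(x+\lambda t)$ and
\[
J_X=(I+\varepsilon e^{-i\varphi_X}n^*)(I+\varepsilon e^{i\varphi_X}n)=e^{(x+\lambda t)U_1}J_0\,e^{-(x+\lambda t)U_1}.
\]
Let $C_-$ be the boundary value from below of the Cauchy integral. Then $-C_-$ is the orthogonal projection of $L^2(\mathbb R)$ onto the negative frequencies. For small $\varepsilon>0$ the equation $f=(I+C_-f)(J_X-I)$ is solved by its Neumann series, which converges in $L^2$ uniformly in $X$. The matrix
\[
G(X,\lambda)=I+\frac1{2\pi i}\int\frac{f(s)\,ds}{s-\lambda}
\]
is the unique solution of the Riemann--Hilbert problem $G_+=G_-J_X$, $G(\infty)=I$. Since $J_X$ is Hermitian of determinant 1, we have $\det G=1$ and $G(X,\bar\lambda)^*G(X,\lambda)=I$. The jump of $Ge^{(x+\lambda t)U_1}$ does not depend on $X$. By Lemma \ref{Ldress},
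\[
\psi=1-\frac1\pi\int f_{12}\,d\lambda
\]
solves (\ref{NLS}). It is uniformly $O(\varepsilon)$-close to 1, and its derivatives are bounded. Its resolvent $GU_1G^{-1}$ has a non-zero jump on the real line, because $[U_1,J_X]\ne0$ wherever $n\ne0$. By Theorem \ref{Talg} and the uniqueness of the resolvent, $\psi$ is not of the form $c\,\psi_{N,a}$.

It remains to show that $\psi$ is localized. Let $X_q\to\infty$ with $X_q/|X_q|\to(e_1,e_2)$. Fix $Y$ and write $\varphi=\varphi_{X_q+Y}$. Then
\[
|X_q|^{-1}\partial_\lambda\varphi\to\kappa(\lambda):=2\bigl(e_1\lambda+e_2(2\lambda^2+1)\bigr)/\rho ,
\]
and $\kappa$ has at most two zeros. For $h\in L^2$ with compact support and any integer $j\ne0$,
\[
C_-(he^{ij\varphi})+{\bf 1}_{\{j\kappa<0\}}he^{ij\varphi}\to0\ \text{ in }L^2,\qquad\int he^{ij\varphi}\,d\lambda\to0 .
\]
Indeed, by density we may take $h$ smooth and supported where $\kappa\ne0$. Both claims then follow by integrating by parts in the Fourier transform of $he^{ij\varphi}$.

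By induction, each term of the Neumann series for $f$ differs by $o(1)$ in $L^2$ from a finite sum $\sum_jh_je^{ij\varphi}$. Here the $h_j$ have compact support and depend on neither $q$ nor $Y$. So the integral of this term tends to $\int h_0\,d\lambda$. Hence $\psi(X_q+Y)$ converges, locally uniformly in $Y$, to a constant. This constant solves (\ref{NLS}) and is close to 1, so it has modulus 1. Every sequence tending to infinity has a subsequence of the above kind, so $\psi$ is localized. Finally, $\Theta>0$ by Theorem \ref{Tmain}.\epf

\end{document}
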